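\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\let\Re=\undefined \DeclareMathOperator{\Re}{Re}
\let\Im=\undefined \DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\def\T{\mathbb T}
\def\cP{\mathcal P}
\def\cF{\mathcal F}
\def\e{\varepsilon}

\begin{document}
\title{On the growth of orthonormal polynomials in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\phi_n$ be the orthonormal polynomials of a measure on the unit circle whose density is bounded away from zero. Steklov's conjecture that they are bounded is known to fail along sparse sequences of degrees. We show that it can fail along every subsequence, even for a continuous weight. We also describe all sequences $\{\omega_n\}$ for which $\|\phi_n\|_\infty\ge\omega_n$ can hold for every large $n$. For increasing sequences, the necessary and sufficient condition is
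\[
\sum_n \omega_n^4\,n^{-2}<\infty ,
\]
so the critical rate is $n^{1/4}$. The critical exponent for polynomials orthonormal on a segment is also $1/4$.
\end{abstract}

\part*{Introduction.}

Let $\rho$ be an integrable weight on $[-1,1]$ and let $p_n$ be its orthonormal polynomials. Steklov \cite{St} conjectured in 1921 that $\{p_n\}$ stays bounded inside the interval if $\rho\ge\delta>0$. The early work is surveyed in \cite{Su}. The question is usually transferred to the unit circle $\T$. Let $m$ be normalized Lebesgue measure and let $S_\delta$, $0<\delta<1$, consist of the probability measures $\sigma\ge\delta m$. The orthonormal polynomials $\phi_n=\phi_n(\cdot,\sigma)$ of such a measure satisfy
\begin{equation}\label{ces}
\frac1n\sum_{j<n}|\phi_j(z)|^2\le\frac1\delta,\qquad z\in\T,
\end{equation}
and $\|\phi_n\|_\infty=o(\sqrt n)$ (see \cite{Ge,Ne}, and \cite{NTZ} for related estimates). Rakhmanov disproved the conjecture in \cite{R1} and came within a logarithmic factor of $\sqrt n$ in \cite{R2}. Aptekarev, Denisov and Tulyakov removed that factor.

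\begin{theorem}[\cite{ADT}]\label{known}
If $0<\delta<1$ and $\beta_n\to0$, there is $\sigma\in S_\delta$ such that $\|\phi_n\|_\infty\ge\beta_n\sqrt n$ for infinitely many $n$.
\end{theorem}

Ambroladze \cite{Am} found a positive continuous weight with unbounded polynomials, and Denisov \cite{De} obtained power growth for weights bounded above and below. Upper bounds for BMO and Muckenhoupt weights are proved in \cite{DR,AAD}. See \cite{BN} for a recent overview.

All these counterexamples provide growth along a subsequence of degrees only. They leave open the following weak form of the conjecture.

\smallskip
{\it Does every $\sigma\in S_\delta$ have a uniformly bounded subsequence of orthonormal polynomials? If not, how large can the polynomials be in all degrees at once?}
\smallskip

There are reasons to expect a bounded subsequence. By \eqref{ces}, one exists at each individual point of $\T$. Moreover, the measures $|\phi_n|^{-2}m$ converge weakly to $\sigma$, so a uniformly bounded subsequence forces $\sigma\in S_\delta$ for some $\delta$. A positive answer would therefore characterize Steklov's condition. We are not aware of an earlier result that decides the first question.

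We show that its answer is negative, and we answer the second question completely. For a positive sequence $\{\omega_n\}_{n\ge1}$, put
\[
\ell_n=\min_{k\ge1}\Bigl(\frac{k}{\omega_k^2}+|n-k|\Bigr),
\]
and call the sequence {\it admissible} if $\sum_n\ell_n^{-2}<\infty$.

\begin{theorem}\label{main}
Let $0<\delta<1$. A measure $\sigma\in S_\delta$ satisfying
\begin{equation}\label{all}
\|\phi_n(\cdot,\sigma)\|_\infty\ge\omega_n\quad\text{for all large }n
\end{equation}
exists if and only if $\{\omega_n\}$ is admissible. In that case $\sigma$ can be taken absolutely continuous. A nondecreasing sequence is admissible if and only if $\sum_n\omega_n^4n^{-2}<\infty$.
\end{theorem}

For example, $\omega_n=n^{1/4}(\ln n)^{-\kappa}$ is possible exactly when $\kappa>1/4$. The quantitative counterpart of Theorem \ref{main} concerns the extremal problem
\[
M_{n,k,\delta}=\sup_{\sigma\in S_\delta}\ \min_{n\le j<n+k}\|\phi_j(\cdot,\sigma)\|_\infty .
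\]

\begin{theorem}\label{var}
If $0<\delta<1$ and $1\le k\le n$, then
\[
c(\delta)\,n^{1/2}k^{-1/4}\le M_{n,k,\delta}\le C(\delta)\,n^{1/2}k^{-1/4}.
\]
\end{theorem}

{\bf Remark.} The case $k=1$ is the main estimate of \cite{ADT}. Theorem \ref{known} is a special case of Theorem \ref{main}: if $\sum_j\beta_{n_j}^2<\infty$, the sequence equal to $\beta_{n_j}\sqrt{n_j}$ at $n_j$ and to $1$ elsewhere is admissible. Our proofs use neither of these results.
\smallskip

Continuity of the weight does not save the weak conjecture.

\begin{theorem}\label{cont}
For every $\e\in(0,1/2)$ there is a continuous weight $w$ on $\T$ such that $|w-1|\le\e$ and $\lim_{n\to\infty}\|\phi_n(\cdot,w)\|_\infty=\infty$.
\end{theorem}

In Steklov's original setting we obtain the following. Here $\Delta\subset(-1,1)$ is any nondegenerate closed segment and $\|f\|_\Delta=\max_\Delta|f|$.

\begin{theorem}\label{line}
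{\rm (a)} An integrable weight $\rho\ge1$ on $[-1,1]$ with $\|p_n\|_\Delta+\|p_{n+1}\|_\Delta\ge\omega_n$ for all large $n$ exists if and only if $\{\omega_n\}$ is admissible. In particular, $\sum_n\|p_n\|_\Delta^4\,n^{-2}<\infty$ for every integrable $\rho\ge1$.

{\rm (b)} For every $\kappa>1/2$ there is an integrable $\rho\ge1$ with $\|p_n\|_\Delta\ge n^{1/4}(\ln n)^{-\kappa}$ for all large $n$.
\end{theorem}

{\bf Remark.} For the individual polynomials $p_n$ the exponent $1/4$ is thus sharp, but our result leaves the logarithmic powers $1/4<\kappa\le1/2$ undecided.
\smallskip

Let us describe the method. To serve every degree, we superpose many perturbations of $m$, each responsible for a window of consecutive degrees. Explicit formulas for $\phi_n$ do not survive such a superposition. We use instead a criterion for growth whose hypotheses are just two inequalities for the measure (Lemma \ref{crit}). It comes from the extremal property of the reproducing kernel and an interpolation formula. A window of length $L$ near the degree $n$ costs a mass of order $1/L$ and yields $\|\phi_n\|_\infty^2\gtrsim n/L$. About $n/L$ windows cover $[n,2n]$, which explains the critical values $L=n^{1/2}$ and $\|\phi_n\|_\infty=n^{1/4}$. The positions of the perturbations are chosen by minimizing an interaction energy.

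The first part of the paper contains the upper bounds. The second contains the construction and completes the proofs of Theorems \ref{main} and \ref{var}. The third treats continuous weights and the segment. Two auxiliary lemmas are proved in the Appendixes.

\medskip
We use the following notation. Measures are finite and positive, and a weight $w$ is identified with the measure $wm$. It is {\it even} if $w(\bar z)=w(z)$. The norms in $L^p(m)$ and $L^2(\sigma)$ are $\|\cdot\|_p$ and $\|\cdot\|_\sigma$, and $\|\sigma\|$ is the total mass. We write $F\lesssim G$ for $F\le CG$, and $F\sim G$ for a two-sided bound. The constants are absolute unless other fixed parameters are indicated. The space of polynomials of degree less than $n$ is $\cP_n$. We put
\[
D_r(z)=1+z+\dots+z^{r-1},\qquad \cF_r=|D_r|^2/r\quad\text{on }\T .
\]

The following facts are standard \cite{Si,Sz}. If $\Phi_n$ are the monic orthogonal polynomials, $\gamma_n$ the Schur parameters, and $\phi_n^*(z)=z^n\overline{\phi_n(1/\bar z)}$, then
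\begin{equation}\label{rec}
\sqrt{1-|\gamma_n|^2}\,\phi_{n+1}=z\phi_n-\bar\gamma_n\phi_n^*,\qquad
\|\Phi_n\|_\sigma^2=\|\sigma\|\prod_{j<n}(1-|\gamma_j|^2).
\end{equation}
The reproducing kernel $K_n(z,\zeta)=\sum_{j<n}\phi_j(z)\overline{\phi_j(\zeta)}$ of $\cP_n$ satisfies
\begin{equation}\label{ext}
K_n(z,z)=\max\{|P(z)|^2:\ P\in\cP_n,\ \|P\|_\sigma\le1\},
\end{equation}
\begin{equation}\label{cd}
(1-z\bar\zeta)K_n(z,\zeta)=\phi_n^*(z)\overline{\phi_n^*(\zeta)}-\phi_n(z)\overline{\phi_n(\zeta)} .
\end{equation}
In particular,
\begin{equation}\label{two}
|z-\zeta|\,|K_n(z,\zeta)|\le2|\phi_n(z)|\,|\phi_n(\zeta)|,\qquad z,\zeta\in\T .
\end{equation}

\part{The upper bounds}

\section{The duration of a peak.}

A large value of $\phi_k$ must persist over the preceding degrees unless the Schur parameters there are large. The next lemma makes this quantitative.

\begin{lemma}\label{peak}
Suppose that $\{\gamma_j\}\in\ell^2$, and put $g_j=\ln\frac{1+|\gamma_j|}{1-|\gamma_j|}$. There are positive integers $d_k$ such that
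\[
d_k|\phi_k(z)|^2\le eK_{k+1}(z,z),\quad z\in\T,\qquad
\sum_{n\ge1}\Bigl(\min_{k\ge1}\,(d_k+|n-k|)\Bigr)^{-2}\lesssim1+\sum_{j\ge0}g_j^2<\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{rec}, $|\phi_{j+1}|^2\le e^{g_j}|\phi_j|^2$ on $\T$. Put $g_{-1}=2$ and $g_j=0$ for $j<-1$. Let $d_k$ be the largest $d\ge1$ with $g_{k-d+1}+\dots+g_{k-1}\le1$, an empty sum being zero. Then $d_k\le k+1$ and $|\phi_k|^2\le e|\phi_j|^2$ for $k-d_k<j\le k$. Summation over $j$ gives the first inequality.

By maximality, $g_{k-d_k}+\dots+g_{k-1}>1$. All these indices lie within the distance $R=d_k+|n-k|$ of $n$. Hence the discrete Hardy--Littlewood maximal function of $g$ at $n$ is at least $1/(3R)$, for every $k$. The maximal theorem in $\ell^2(\mathbb Z)$ gives the second inequality.
\end{proof}

Let $\sigma\in S_\delta$. Since $\|\Phi_n\|_\sigma^2\ge\delta\|\Phi_n\|_2^2\ge\delta$, formula \eqref{rec} gives $\prod_j(1-|\gamma_j|^2)\ge\delta$. Thus $g_j\le2|\gamma_j|/\delta$ and $\sum_{j\ge0} g_j^2\le C(\delta)$. By Lemma \ref{peak} and \eqref{ces},
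\[
k/\|\phi_k\|_\infty^2\ge\delta d_k/(2e).
\]
So the sequence $\{\|\phi_n\|_\infty\}$ is admissible, with $\sum\ell_n^{-2}\le C(\delta)$. Admissibility is preserved if we decrease the terms or change finitely many of them. This proves the necessity in Theorem \ref{main}.

For every sequence we have
\begin{equation}\label{ell}
\ell_n\le n/\omega_n^2 .
\end{equation}
Therefore
\[
\sum_{n\ge1}\|\phi_n\|_\infty^4\,n^{-2}\le C(\delta),\qquad\sigma\in S_\delta,
\]
and the upper bound in Theorem \ref{var} follows by keeping $k$ terms of this series.

Inequality \eqref{ell} also shows that admissible sequences satisfy $\sum\omega_n^4n^{-2}<\infty$. Conversely, let $\{\omega_n\}$ be nondecreasing. Considering $k\le2n$ with $k\ge n/2$ and the remaining $k$ separately, we get $\ell_n^{-2}\le4n^{-2}(1+\omega_{2n}^4)$. This proves the last assertion of Theorem \ref{main}.

\part{The lower bounds. The proofs of Theorem \ref{main} and Theorem \ref{var}}

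\section{One window of degrees.}

A {\it window} is the set of integers in an interval
\[
J=[L(h+1),L(h+2)),\qquad h\ge1,\quad L\ge2,
\]
where $h$ and $L$ are integers. Note that $n\le3hL$ for $n\in J$. We start from the following polynomial, constructed in Appendix A.

\begin{lemma}\label{G}
For every $h\ge1$ there is a polynomial $G$ of degree $h$, with $h$ simple zeros on $\T$, such that
\[
\|G\|_2\lesssim1,\qquad G(1)\sim\sqrt h,\qquad |G(\lambda)|\ge G(1)/2\quad\text{if }\lambda^3=1,
\]
and
\begin{equation}\label{leb}
\sum_{G(\xi)=0}\frac1{|G'(\xi)|\,|\xi^3-1|}\lesssim1 .
\end{equation}
\end{lemma}

With each window we associate a test polynomial $T$ and a weight $u$. Put
\[
Z=\{a:\ a^{3L}=1,\ a\ne1\},\qquad q=\lceil\log_2(hL)\rceil,\qquad\eta=8q/L .
\]

\begin{lemma}\label{block}
There are $T\in\cP_{L(h+1)}$ and a continuous function $u\ge0$ on $\T$ such that
\begin{equation}\label{B1}
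\|T\|_2\le1,\qquad|T(1)|^2\gtrsim hL,\qquad\|u\|_1\le1,\qquad\|T\|_u\le1,
\end{equation}
\begin{equation}\label{B2}
|P(1)|\lesssim\sqrt h\,\|P\|_u+\|P\|_2+\sum_{a\in Z}\frac{|P(a)|}{L^2|a-1|^2},\qquad P\in\cP_{L(h+2)},
\end{equation}
\begin{equation}\label{B3}
u(z)=0\quad\text{and}\quad|T(z)|\le1\qquad\text{for }z\in\T,\ |z-1|\ge\eta .
\end{equation}
\end{lemma}

\begin{proof}
Take $t=\lceil4/\eta\rceil$, $r=\lceil L/4\rceil$, and
\[
E=(D_t/t)^q,\qquad F=(D_r/r)^2 .
\]
Both polynomials have degree less than $L/2$, equal $1$ at $z=1$, and are bounded by $1$ on $\T$. From $|D_t(z)|\le2/|z-1|$ and the same bound for $D_r$ we get, on $\T$,
\[
|E(z)|\le\frac1{hL}\quad\text{if }|z-1|\ge\eta,\qquad|F(z)|\le\frac{64}{L^2|z-1|^2}.
\]
Since $|F|=\cF_r/r$ is a trigonometric polynomial of degree less than $L$,
\begin{equation}\label{per}
\sum_{\zeta^L=\xi}|F(\zeta)|=L/r\le4,\qquad\xi\in\T .
\end{equation}

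The polynomial $S(z)=G(z^L)(z^{3L}-1)$ has $L(h+3)$ simple zeros. If $P\in\cP_{L(h+2)}$, then $\deg(PEF)\le\deg S-2$, so the residues of $PEF/S$ add up to zero. We have
\[
|S'(a)|=3L|G(a^L)|\ \text{ if }a^{3L}=1,\qquad
|S'(\zeta)|=L|G'(\zeta^L)|\,|\zeta^{3L}-1|\ \text{ if }G(\zeta^L)=0 .
\]
Isolating the residue at $1$ gives
\[
|P(1)|\le2\sum_{a\in Z}|F(a)P(a)|+3G(1)\int|PE|\,d\nu,\qquad
\nu=\sum_{G(\zeta^L)=0}\frac{|F(\zeta)|\,\delta_\zeta}{|G'(\zeta^L)|\,|\zeta^{3L}-1|},
\]
where $\delta_\zeta$ is the unit mass at $\zeta$. By \eqref{leb} and \eqref{per}, $0<\|\nu\|\lesssim1$.

Let $\nu_0$ be the restriction of $\nu/\|\nu\|$ to $\{|z-1|<\eta\}$. Outside this arc,
\[
\sqrt h\,|PE|\le\sqrt h\,\sqrt{3hL}\,\|P\|_2/(hL)\lesssim\|P\|_2 .
\]
Hence \eqref{B2} holds with $\nu_0$ in place of $u$.

Now put
\[
T(z)=\frac{G(z^L)D_r(z)}{\sqrt r\,\|G\|_2}\,E(z).
\]
The fraction has unit norm in $L^2(m)$ because $r\le L$. Thus $\|T\|_2\le1$, and $|T|\le\sqrt{L(h+1)}/(hL)\le1$ when $|z-1|\ge\eta$. Also $\deg T<L(h+1)$, $|T(1)|^2=rG(1)^2/\|G\|_2^2\gtrsim hL$, and $T$ vanishes on the support of $\nu_0$.

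Finally, let $u$ be the convolution of $\nu_0$ with a continuous probability density concentrated near $1$. If the density is concentrated enough, $u$ is supported in $\{|z-1|<\eta\}$ and
\[
\bigl|\,\|P\|_u^2-\|P\|_{\nu_0}^2\bigr|\le\|P\|_2^2/h
\]
on the finite-dimensional space $\cP_{L(h+2)}$. This gives \eqref{B2} and $\|T\|_u\le1$.
\end{proof}

\begin{lemma}[Criterion for growth]\label{crit}
For every $A\ge1$ there are positive constants $\Lambda,R,c$, depending only on $A$, with the following property. Let $T,u$ correspond to a window $J$, and let $0<\mu\le1$, $\mu L\ge\Lambda$. Suppose that
\begin{equation}\label{hyp}
\sigma\ge A^{-1}(1+\mu u)\,m,\qquad\|T\|_\sigma^2\le A .
\end{equation}
Then for every $n\in J$ there is $a\in\T$ such that
\[
|a-1|\le R/L,\qquad|a-1|\,|K_n(a,1)|\ge ch .
\]
\end{lemma}

\begin{proof}
Let $P=K_n(\cdot,1)\in\cP_{L(h+2)}$. Since $T\in\cP_n$, formula \eqref{ext} gives
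\[
P(1)=\|P\|_\sigma^2\ge|T(1)|^2/A\gtrsim hL/A .
\]
Since $\sigma\ge m/A$, it also gives $K_n(z,z)\le An$ on $\T$. Hence $\|P\|_\infty\le3AhL$ and
\[
\mu\|P\|_u^2+\|P\|_2^2\le AP(1)\le3A^2hL .
\]
Using $hL\ge\mu L\ge\Lambda$, we obtain
\[
\sqrt h\,\|P\|_u+\|P\|_2\lesssim AhL\,\Lambda^{-1/2}.
\]
The points of $Z$ are $a_j=e^{2\pi ij/(3L)}$ with $1\le|j|\le3L/2$, and $L|a_j-1|\sim|j|$. The terms of the sum in \eqref{B2} with $L|a-1|>R$ therefore contribute $O(AhL/R)$. Altogether,
\[
hL/A\lesssim AhL\,(\Lambda^{-1/2}+R^{-1})+\max_{a\in Z,\ |a-1|\le R/L}|P(a)| .
\]
For $\Lambda$ and $R$ large in terms of $A$, the maximum is $\gtrsim hL/A$. It remains to note that $|a-1|\gtrsim1/L$ on $Z$.
\end{proof}

\section{Many windows at once.}

Adding mass to $\sigma$ preserves the first inequality in \eqref{hyp}. The second one must be secured for all windows simultaneously. Random rotations would secure it only for most of them, so we use a local optimality argument of the kind familiar from graph partitioning \cite{Lo}.

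\begin{lemma}\label{place}
Let $X$ be a compact metric space with a Borel probability measure. Let $c_{kj}\ge0$ be continuous functions on $X\times X$, where $k,j$ run over a finite or countable set. Assume that the means in $x$ of
\[
c_{kj}(x,y),\qquad c_{kj}(y,x),\qquad c_{kk}(x,x)
\]
are at most $A_0$ for all $k,j,y$. If $\mu_j>0$ and $\sum\mu_j\le1$, then there are points $x_k\in X$ with
\[
\sum_j\mu_jc_{kj}(x_k,x_j)\le2A_0\qquad\text{for every }k .
\]
\end{lemma}

\begin{proof}
The function $U=\sum_{k,j}\mu_k\mu_jc_{kj}(x_k,x_j)$ is lower semicontinuous on the compact product of copies of $X$, and its mean is at most $A_0$. It therefore attains a finite minimum. Take a minimizer, fix $k$, and let $U_k$ be the sum of the terms that involve the index $k$. The other terms do not depend on $x_k$. So $U_k$ does not exceed its own mean in the variable $x_k$, and
\[
\mu_k\sum_j\mu_jc_{kj}(x_k,x_j)\le U_k\le A_0\mu_k^2+2A_0\mu_k\sum_{j\ne k}\mu_j\le2A_0\mu_k .\qedhere
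\]
\end{proof}

\begin{lemma}\label{super}
Let $\Gamma\subset\T$ be a nondegenerate closed arc. Let $J_k$ be windows of lengths $L_k$, and let $\mu_k>0$, $\sum\mu_k\le1$. There is an even weight $w\ge1$ with $\|w\|_1\le1+2\sum\mu_k$ and the following property. If $B\ge1$ and $B^{-1}wm\le\sigma\le Bwm$, then
\[
\max_\Gamma|\phi_n(\cdot,\sigma)|^2\ge c\,n/L_k\qquad\text{whenever }n\in J_k\text{ and }\mu_kL_k\ge\Lambda .
\]
The positive constants $c,\Lambda$ depend only on $\Gamma$ and $B$.
\end{lemma}

\begin{proof}
Let $T_k,u_k$ be given by Lemma \ref{block}. Let $X$ be the closed middle half of $\Gamma$ with normalized arc length, and put
\[
c_{kj}(\alpha,\beta)=\int_\T|T_k(z\bar\alpha)|^2\bigl(u_j(z\bar\beta)+u_j(\bar z\bar\beta)\bigr)\,dm(z).
\]
By \eqref{B1}, the integral of $c_{kj}$ over $\T$ in either variable is at most $2$. The same is true of
\[
c_{kk}(\alpha,\alpha)=\|T_k\|_{u_k}^2+\int_\T|T_k(y)|^2u_k(\bar y\bar\alpha^2)\,dm(y).
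\]
Lemma \ref{place}, with $A_0=2/m(X)$, now provides points $\alpha_k\in X$. Define
\[
w(z)=1+\sum_j\mu_j\bigl(u_j(z\bar\alpha_j)+u_j(\bar z\bar\alpha_j)\bigr).
\]
Then $\int|T_k(z\bar\alpha_k)|^2w\,dm\le1+2A_0$ for every $k$. After the rotation that takes $\alpha_k$ to $1$, the measure $\sigma$ satisfies \eqref{hyp} with $A=B(1+2A_0)$.

Since $L_k\ge\Lambda$, we can increase $\Lambda$ so that the points of $\T$ within $R/L_k$ of $X$ belong to $\Gamma$. Lemma \ref{crit} and \eqref{two} give $2\max_\Gamma|\phi_n|^2\ge ch_k\ge cn/(3L_k)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{var}]
Fix any $\Gamma$, take $B=2$, and let $\Lambda$ be as in Lemma \ref{super}. Put $L=\lceil C\sqrt k\rceil$, where $C=C(\delta)$ is large. If $n<2L$, the trivial bound $\|\phi_j\|_\infty\ge1$ suffices. Otherwise $[n,n+k)$ is covered by at most $k/L+2$ windows of length $L$. Give each of them the mass $\mu=\Lambda/L$. The total is at most $\Lambda(C^{-2}+2C^{-1})\le(1-\delta)/2$. Thus $\|w\|_1\le2-\delta\le1/\delta$, and $\sigma=wm/\|w\|_1$ belongs to $S_\delta$. Lemma \ref{super} gives $\|\phi_j\|_\infty^2\ge cn/L$ for $n\le j<n+k$.
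\end{proof}

The sufficiency in Theorem \ref{main} holds in a stronger form: the growth takes place on a prescribed arc and is shared by all measures comparable to the one constructed.

\begin{theorem}\label{strong}
Let $\{\omega_n\}$ be admissible, let $\Gamma$ be a nondegenerate closed arc, and let $0<\e<1$. There is an even weight $w\ge1$ with $\|w\|_1\le1+\e$ such that
\[
\lim_{n\to\infty}\omega_n^{-1}\max_\Gamma|\phi_n(\cdot,\sigma)|=\infty
\]
for every $\sigma$ that satisfies $B^{-1}wm\le\sigma\le Bwm$ with some $B$.
\end{theorem}

\begin{proof}
We have $|\ell_n-\ell_{n'}|\le|n-n'|$ and $\ell_n\to\infty$. Call a dyadic interval of integers $I=[i2^s,(i+1)2^s)$, $s\ge0$, {\it good} if $i\ge2$ and $|I|\le\ell_n$ for all $n\in I$. The maximal good intervals are disjoint and cover all large integers.

Let $I$ be maximal with $i\ge4$. Its dyadic parent is not good, so $\ell_{n'}<2|I|$ at some point of the parent. Hence $\ell_n<4|I|$ on $I$, and
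\[
|I|^{-1}\le16\sum_{n\in I}\ell_n^{-2}.
\]
There are at most two intervals of each length with $i<4$. Consequently $\sum|I|^{-1}<\infty$, the sum being over all maximal good intervals.

Choose powers of two $N_I\to\infty$ with $\sum N_I^3/|I|<\infty$. Discard finitely many intervals so that this sum is at most $\e/2$. Split each remaining $I$ into $N_I$ windows of length $L=|I|/N_I\ge2$, and give each of them the mass $\mu=N_I/L$. The total mass is at most $\e/2$, and $\mu L=N_I\to\infty$. For $n\in I$, inequality \eqref{ell} gives
\[
n/L\ge N_I\,n/\ell_n\ge N_I\,\omega_n^2 .
\]
Now apply Lemma \ref{super}.
\end{proof}

Taking $1+\e\le1/\delta$ and $\sigma=wm/\|w\|_1$, we obtain \eqref{all}. Theorem \ref{main} is proved.

\part{Continuous weights and the segment}

\section{The proof of Theorem \ref{cont}.}

We need the following smoothed form of Rakhmanov's example \cite{R1}; see also \cite{Am,De}. A proof is included in Appendix B.

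\begin{lemma}\label{rakh}
For any $\e\in(0,1/2)$ and $N>0$ there are $h\ge1$ and a continuous weight $W$ with $|W-1|\le\e$ and $|\phi_h(1,W)|^2\ge N$.
\end{lemma}

The next lemma turns one large polynomial into a range of them, at the cost of one short arc. The comparison of two weights in its proof is a kernel version of Bernstein's method \cite{Be}, which is used for localization in \cite{ADT}.

\begin{lemma}\label{loc}
For $W,h$ as above there is $R$ with the following property. Let $L\ge R$ be an integer, let $|w-1|\le1/2$, and suppose that $w(z)=W(z^L)$ for $|z-1|\le R/L$. Then
\[
\|\phi_n(\cdot,w)\|_\infty^2\ge N/2,\qquad(h+\tfrac14)L\le n\le(h+\tfrac34)L .
\]
\end{lemma}

\begin{proof}
The weight $V(z)=W(z^L)$ has the orthonormal polynomials
\[
\phi_{jL+s}(z,V)=z^s\phi_j(z^L,W),\qquad0\le s<L .
\]
Let $a=e^{2\pi i/L}$ and $n=hL+s$. Since $D_L(a)=0$ and $L/4\le s\le3L/4$,
\[
|a-1|\,|K_n(a,1,V)|=|\phi_h(1,W)|^2\,|1-a^s|\ge\sqrt2\,N .
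\]
The reproducing properties of the two kernels give
\[
K_n(a,1,V)-K_n(a,1,w)=\int_{|z-1|>R/L}K_n(z,1,V)\,\overline{K_n(z,a,w)}\,(w-V)\,dm .
\]
Put $C_W=\|\phi_h(\cdot,W)\|_\infty^2$. Then $|K_n(z,1,V)|\le2C_W/|z-1|$ by \eqref{two}, and $\|K_n(\cdot,a,w)\|_2^2\le4n\le8hL$ by \eqref{ext}. By Cauchy--Schwarz, the integral is $O(C_WL\sqrt{h/R})$. For large $R$ we conclude that $|a-1|\,|K_n(a,1,w)|\ge N$, and \eqref{two} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
For $j\ge1$, let $W_j,h_j,R_j$ correspond to the parameters $\e/j$ and $N=j$. Starting from a large integer $L_{j,1}$, define
\[
L_{j,i+1}=\Bigl\lfloor\frac{h_j+3/4}{h_j+1/4}\,L_{j,i}\Bigr\rfloor .
\]
This sequence grows geometrically in $i$. The intervals $[(h_j+\frac14)L_{j,i},(h_j+\frac34)L_{j,i}]$ cover $[n_j,\infty)$, where $n_j=(h_j+\frac14)L_{j,1}$. Take $L_{j,1}$ so large that $n_j$ increases to infinity and $\sum_iR_j/L_{j,i}\le2^{-j}/10$. For each $j$, retain finitely many $i$ whose intervals cover $[n_j,n_{j+1}]$.

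We can choose centers $\alpha_{j,i}\in\T$ so that the arcs $\{|z-\alpha_{j,i}|\le2R_j/L_{j,i}\}$ are disjoint. Let $0\le\chi_{j,i}\le1$ be continuous, supported on the corresponding arc, and equal to $1$ for $|z-\alpha_{j,i}|\le R_j/L_{j,i}$. Put
\[
w(z)=1+\sum_{j,i}\chi_{j,i}(z)\Bigl(W_j\bigl((z\bar\alpha_{j,i})^{L_{j,i}}\bigr)-1\Bigr).
\]
The terms have disjoint supports and tend to zero uniformly. So $w$ is continuous and $|w-1|\le\e$. Lemma \ref{loc}, after a rotation, gives $\|\phi_n(\cdot,w)\|_\infty^2\ge j/2$ for $n_j\le n\le n_{j+1}$.
\end{proof}

{\bf Remark.} For this weight $\min_\T|\phi_n|^{-2}\to0$. Thus no subsequence of the Bernstein--Szeg\H{o} (autoregressive) approximations $|\phi_n|^{-2}$ converges uniformly to the positive continuous density $w$.

\section{The proof of Theorem \ref{line}.}

Weights $\rho$ on $[-1,1]$ correspond to even weights $w(e^{i\theta})=\pi\rho(\cos\theta)|\sin\theta|$ on $\T$. The Schur parameters of $w$ are real, and by \cite[Theorem 11.5]{Sz},
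\begin{equation}\label{map}
p_n(\cos\theta)=\sqrt{\frac2{1-\gamma_{2n-1}}}\,\Re Y_n(z),\qquad Y_n(z)=z^{-n}\phi_{2n}(z,w),\quad z=e^{i\theta}.
\end{equation}
Let $\Gamma=\{e^{i\theta}:0<\theta<\pi,\ \cos\theta\in\Delta\}$. In this section the constants may depend on $\Delta$ and $\kappa$, and in part (a) also on $\rho$.

\subsection{Part (a)}
If $\rho$ is bounded away from zero, then $w\gtrsim|z^2-1|^2$. Hence $\|\Phi_n\|_w\gtrsim\|(z^2-1)\Phi_n\|_2\ge1$, and $\{\gamma_j\}\in\ell^2$ by \eqref{rec}. Applying the bound $\|Q\|_\infty^2\le(n+2)\|Q\|_2^2$ to $Q=(z^2-1)P$, $P\in\cP_n$, we also get $K_n(z,z)\lesssim n$ on $\Gamma$.

Since $\gamma_j\to0$, the recursion gives $Y_{n+1}=zY_n+o(|Y_n|)$ uniformly on $\T$. For $z\in\Gamma$ and any complex $Y$ we have $|\Re Y|+|\Re(zY)|\sim|Y|$. So \eqref{map} implies
\begin{equation}\label{amp}
\|p_n\|_\Delta+\|p_{n+1}\|_\Delta\sim\max_\Gamma|\phi_{2n}|\qquad\text{for large }n .
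\end{equation}

Suppose the left side is at least $\omega_n$ for large $n$. Lemma \ref{peak} gives $k/\omega_k^2\gtrsim d_{2k}$. Hence $\ell_n\gtrsim\min_k(d_{2k}+|2n-2k|)$, and $\{\omega_n\}$ is admissible. The choice $\omega_n=\|p_n\|_\Delta$ together with \eqref{ell} gives the convergence of the series in (a).

Conversely, let $\{\omega_n\}$ be admissible. Then so is $\omega_n'=\omega_{\lceil n/2\rceil}$, because $\ell_n'\ge\ell_{\lceil n/2\rceil}$. Apply Theorem \ref{strong} to $\{\omega_n'\}$. The weight $\pi w$ corresponds to an integrable $\rho\ge1$, and \eqref{amp} gives the required bound.

\subsection{Part (b)}
To estimate $\Re Y_n$ from below we will need an upper bound for $|Y_n|$. We obtain it by keeping the perturbations well separated.

\smallskip
{\bf 1. The choice of the weight.} Fix $b\in(1,2\kappa)$, and let $\Lambda,R$ be given by Lemma \ref{crit} with $A=2$. Let $s_0$ be large. For $s\ge s_0$, let $L_s$ be the power of two in $[2^{s/2}s^b,2^{s/2+1}s^b)$ and put $N_s=2^s/L_s$. Then
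\[
N_s\sim2^{s/2}s^{-b},\qquad N_s/L_s\le s^{-2b}.
\]
Split $[2^s,2^{s+1})$ into $N_s$ windows of length $L_s$. Each has $h\sim N_s$ and $\eta\sim s/L_s$, and we give each the mass $\mu=\Lambda/L_s$. To the $i$-th window, $0\le i<N_s$, assign the point $\alpha\in\T$ with
\[
\arg\alpha=\theta_*+\sum_{t>s}t^{-b}+\frac{i\,s^{-b}}{2N_s},
\]
where $e^{i\theta_*}$ is the midpoint of $\Gamma$. Assign to it also the arc $\{|z-\alpha|\le\eta\}$ and the function $\mu u(z\bar\alpha)$ supported there. Add the reflections of these arcs and functions in the real axis. Enumerate the resulting arcs, masses and functions as $I_k,\mu_k,v_k$, and put
\[
w=1+\sum_kv_k .
\]

Centers of the same level $s$ form a progression with step $s^{-b}/(2N_s)$. The ratio of $\eta$ to this step is $O(s^{1-b})$. Centers of different levels $s,t$ are at distance $\gtrsim\min(s,t)^{-b}$, which is much larger than the lengths of both arcs. So, for large $s_0$, the arcs are disjoint and lie in $\Gamma$ or its reflection, and their distances are comparable to those of their centers. If $I_k$ has level $s$, then
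\[
\sum_{j\ne k}\frac{\mu_j}{\dist(I_j,I_k)}\lesssim\frac{N_s}{L_s}\,s^b\ln N_s+\sum_{t\ge s_0}\frac{N_t}{L_t}\,t^b\lesssim s_0^{1-b}.
\]
We fix $s_0$ so large that
\begin{equation}\label{sep}
\sum_k\mu_k\le1,\qquad\sum_{j\ne k}\frac{\mu_j}{\dist(I_j,I_k)}\le\frac14\quad\text{for all }k .
\end{equation}

{\bf 2. The upper bound.} We claim that for all $n$ and $k$,
\begin{equation}\label{up}
|\phi_n(z,w)|\le2+2\sqrt{n\mu_k},\qquad z\in I_k .
\end{equation}
Let $\Pi$ be the Fourier projection onto $\cP_n$. Its kernel $D_n(z\bar\zeta)$ is bounded by $2/|z-\zeta|$. The orthogonality relations for $\Phi=\Phi_n$ say that $\Pi(\Phi w)=0$, that is,
\[
\Phi+\sum_j\Pi(\Phi v_j)=z^n .
\]
Put $x_j=\mu_j^{-1/2}\|\Phi\|_{v_j}$ and $x=\sup_jx_j\le\|\Phi\|_\infty$. Then $\|\Phi v_j\|_1\le\mu_jx_j$, and \eqref{sep} gives
\begin{equation}\label{field}
|\Phi+\Pi(\Phi v_k)|\le1+x/2\qquad\text{on }I_k .
\end{equation}
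Integrating $\Phi+\Pi(\Phi v_k)$ against $\overline\Phi v_k$, we find
\[
\mu_kx_k^2+\|\Pi(\Phi v_k)\|_2^2\le(1+x/2)\mu_kx_k .
\]
Hence $x\le1+x/2$, so $x\le2$ and $\|\Pi(\Phi v_k)\|_2^2\le4\mu_k$. It follows that $\|\Pi(\Phi v_k)\|_\infty\le2\sqrt{n\mu_k}$. Since $w\ge1$, we have $|\phi_n|\le|\Phi_n|$, and \eqref{field} proves \eqref{up}.

\smallskip
{\bf 3. The lower bound.} Let $n$ be large. Take the window containing $2n$, with its polynomial $T$ and its arc $I_k\subset\Gamma$ centered at $\alpha$. By \eqref{B1}, \eqref{B3} and \eqref{sep},
\[
\int|T(z\bar\alpha)|^2w\,dm\le1+\sum_j\mu_j\le2 .
\]
Thus Lemma \ref{crit} applies. Since $R/L_s\le\eta$ for large $s$, it gives $z,\zeta\in I_k$ with $|z-\zeta|\,|K_{2n}(z,\zeta)|\gtrsim h$. On $\T$ we have $\phi_{2n}=z^nY_n$ and $\phi_{2n}^*=z^n\overline{Y_n}$, so \eqref{cd} yields
\[
h\lesssim\bigl|\Im\bigl(Y_n(z)\overline{Y_n(\zeta)}\bigr)\bigr|\le2\max_{I_k}|Y_n|\,\max_{I_k}|\Re Y_n| .
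\]
By \eqref{up}, $\max_{I_k}|Y_n|\lesssim\sqrt h$. Therefore \eqref{map} gives
\[
\|p_n\|_\Delta\gtrsim\sqrt h\sim n^{1/4}(\ln n)^{-b/2}.
\]
The weight $\pi w$ corresponds to an integrable $\rho\ge1$, and its polynomials differ from these by a constant factor. Since $b/2<\kappa$, the proof is complete. \qed

\part*{Some open problems}

\begin{enumerate}
\item Can $\|p_n\|_\Delta+\|p_{n+1}\|_\Delta$ be replaced by $\|p_n\|_\Delta$ in Theorem \ref{line}(a)? This would close the logarithmic gap left by part (b).
\item What is the largest possible growth in all degrees for weights $1\le w\le C$, and how does its exponent depend on $C$?
\end{enumerate}

\part*{Appendix A.}

Here we prove Lemma \ref{G}. We take $G=Q+Q^*$, where $Q$ has no zeros in the closed disk and combines a Fej\'er peak with a power-like tail. A symmetric polynomial with this profile is the main term of the example in \cite{ADT}. We need three peaks rather than one, and we treat the zeros by means of a Clark measure \cite{Cl}.

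Let $d=\lceil h/6\rceil$ and let $\mathcal R$ be the set of numbers $1,2,4,\dots$ not exceeding $d$. The polynomials
\[
\mathcal A_r(z)=1+2\sum_{j=1}^{r-1}(1-j/r)z^j
\]
satisfy $\Re\mathcal A_r=\cF_r$ on $\T$, $\mathcal A_r(1)=r$ and $\|\mathcal A_r\|_2\le2\sqrt r$. Put
\[
H=h^{-1/2}\mathcal A_d+\sum_{r\in\mathcal R}r^{-2/3}\mathcal A_r=\sum_{j<d}c_jz^j .
\]
Then $c_j>0$, $\|H\|_2\lesssim1$, $H(1)\sim\sqrt h$, and $\Re H\ge1$ in the closed disk. Define
\[
Q(z)=H(z^3),\qquad Q^*(z)=z^hQ(1/z),\qquad G=Q+Q^* .
\]
Note that $\deg Q=3(d-1)<h/2$. If $\lambda^3=1$, then $G(\lambda)=(1+\lambda^h)H(1)$ and $|1+\lambda^h|\ge1$. This proves the three bounds on the size of $G$.

The function $\Theta=Q^*/Q$ is a Blaschke product of degree $h$, with a zero of order greater than $3(d-1)$ at the origin. Hence $G=Q(1+\Theta)$ has $h$ simple zeros $\xi\in\T$, and $|G'(\xi)|=|Q(\xi)|\,|\Theta'(\xi)|$. Comparing residues and the values at the origin, we obtain
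\[
\frac{1-\Theta(z)}{1+\Theta(z)}=\int\frac{\xi+z}{\xi-z}\,d\tau(\xi),\qquad\tau=\sum_{G(\xi)=0}\frac{\delta_\xi}{|\Theta'(\xi)|}.
\]
The Taylor coefficients show that $\tau$ and $m$ have the same moments up to the order $3(d-1)$. In particular,
\[
\int\cF_r(\xi^3)\,d\tau(\xi)=1,\qquad r\in\mathcal R .
\]

Next we locate the zeros. If $\lambda^3=1$, write $\lambda^h=e^{2i\psi}$ with $|\psi|\le\pi/3$. Then
\[
e^{-i\psi-iht/2}\,G(\lambda e^{it})=2\sum_{j<d}c_j\cos\bigl((3j-h/2)t-\psi\bigr)>0\qquad\text{for }|t|<\frac\pi{3h}.
\]
So every zero satisfies $\xi^3=e^{i\theta}$ with $\pi/h\le|\theta|\le\pi$.

Given such a zero, let $r$ be the largest element of $\mathcal R$ with $r|\theta|\le\pi$. Then
\[
2r>\min(d,\pi/|\theta|)\ge\pi/(6|\theta|),\qquad\cF_r(e^{i\theta})\ge4r/\pi^2 .
\]
Thus $|\xi^3-1|\gtrsim1/r$ and $|Q(\xi)|\ge r^{-2/3}\cF_r(\xi^3)\gtrsim r^{1/3}$. Consequently
\[
\frac1{|Q(\xi)|\,|\xi^3-1|}\lesssim r^{2/3}\lesssim\sum_{r'\in\mathcal R}(r')^{-1/3}\cF_{r'}(\xi^3).
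\]
The $\tau$-integral of the left side is the sum in \eqref{leb}. That of the right side is $\sum_{r'\in\mathcal R}(r')^{-1/3}\lesssim1$. \qed

\part*{Appendix B.}

Here we prove Lemma \ref{rakh}. Let $\e'=\e/5$, $\Xi=\{\xi:\xi^h=-1,\ \Im\xi>0\}$, and
\[
\sigma=m+\frac{\e'}h\sum_{\xi\in\Xi}\delta_\xi .
\]
The monic polynomial
\[
\Phi(z)=z^h+\frac{\e'}{(1+\e')h}\sum_{\xi\in\Xi}D_h(z\bar\xi)
\]
equals $-1/(1+\e')$ on $\Xi$. It follows that $\int\Phi\bar z^j\,d\sigma=0$ for $0\le j<h$, so $\Phi=\Phi_h(\cdot,\sigma)$. Since $D_h(\bar\xi)=2/(1-\bar\xi)$, for large $h$ we have
\[
|\Im\Phi(1)|=\frac{\e'}{(1+\e')h}\sum_{\xi\in\Xi}\cot\frac{\arg\xi}2\gtrsim\e\ln h .
\]
Also $\|\Phi\|_\sigma^2\le\|\sigma\|\le2$. Hence $|\phi_h(1,\sigma)|^2\ge N$ if $h$ is large.

Let $W$ be the convolution of $\sigma$ with the de la Vall\'ee Poussin kernel $2\cF_{2h}-\cF_h$. It has the same moments as $\sigma$ up to the order $h$, and
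\[
|W(z)-1|\le\frac{\e'}h\sum_{\xi^h=-1}(2\cF_{2h}+\cF_h)(z\bar\xi)\le5\e'=\e .
\]
So $W$ is a positive continuous weight with $\phi_h(\cdot,W)=\phi_h(\cdot,\sigma)$. \qed

\end{document}
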